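# The spectral gap of three-dimensional insulators with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice electrons in a three-dimensional periodic crystal whose Fermi level lies in a band gap. We prove that, under a weak Coulomb repulsion, the many-body ground state remains unique and keeps a gap independent of the volume. The potential is neither screened nor truncated, and the only symmetries assumed are periodicity and charge conservation. The proof adds the interaction one length scale at a time. Its main step is a study of the dielectric response of excited states, which shows that they cannot significantly lower the zero-point energy of the long-wavelength electric field.

## 1. Introduction

Band theory calls a crystal an insulator when the Fermi level of its one-electron Hamiltonian falls in a gap. Real electrons, however, repel one another through the Coulomb potential. That the gap survives a weak repulsion is taken for granted in solid state physics, and a many-body gap is the standing assumption of most rigorous results on insulating phases.

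The aim of this article is to prove this stability for three-dimensional lattice crystals. On a torus of side $L$, we study
$$H=H_0+\Phi+\frac\lambda2\sum_{x\ne y}G_L(x-y)(n_x-\nu)(n_y-\nu),\qquad G_L(x)=\frac{4\pi}{L^3}\sum_{p\in\frac{2\pi}L\mathbb Z^3\setminus\{0\}}\frac{e^{ip\cdot x}}{p^2}.\tag{1}$$
Here $H_0$ describes a band insulator with $\nu$ electrons per cell, $\Phi$ is a weak short-range interaction, and $G_L$ is the periodic Coulomb potential. We show that $H$ has a unique gapped ground state for $0\le\lambda\le\lambda_c$, with $\lambda_c$ and the gap independent of $L$.

For rapidly decaying interactions the question is well understood. Stability was proved for perturbations of classical and frustration-free models in [24, 4, 21], and for free fermions by Hastings [13] and by De Roeck and Salmhofer [9]. Lapa and Levin [18] treated absolutely summable power laws, and observed that summability cannot be dropped in general. Locality of ground states with long-range interactions is studied in [23, 22, 7], and some non-summable toy models in [11]. The sum of $|x|^{-1}$ over a cube diverges like $L^2$, so none of these results applies to (1). To our knowledge, the stability of the gap for (1) was open.

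Infinite Coulomb crystals are better understood in mean-field theory [8, 5, 6]. One example is Lahbabi's work [17] on defects in the reduced Hartree-Fock model with Yukawa interaction. She splits the response of the crystal into a linear part $\mathcal L$ and a small remainder, and inverts $1+\mathcal L$ in uniformly local spaces. The operator $\mathcal L$ need not be small: its positivity gives the inverse, and commutator estimates show that the inverse is local. Positivity and locality play a similar role in Lemma 6.1, and a similar splitting appears in the proof of Theorem 5.1.

We write the Coulomb energy as an integral, over length scales $\ell$, of squares of smeared electric fields. In a cube of side $\ell$, one dyadic scale has norm of order $\lambda\ell^5$ and expectation of order $\lambda$. The size of the norm is overcome by the resolvent of a non-negative local operator (Lemma 6.1). This leaves a loss of about $\lambda$ in the gap at each of the $\log L$ scales, the same marginal behavior as in the classical dipole gas [10]. To remove it, we invert the time-dependent dielectric operator and show that, in every state of low local energy density, the long-wavelength fields obey the same canonical commutation relations as in the ground state (Theorem 5.1). The uncertainty principle then prevents such a state from lowering their energy. This last picture goes back to Bohm and Pines [3]. We also use Lieb-Robinson bounds [20] and quasi-adiabatic continuation [15, 2].

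The article is organized as follows. Section 2 states the results. Section 3 contains propagation estimates, and Section 4 estimates on fluctuations. The dielectric response is studied in Section 5, and the proof is completed in Section 6.

## 2. Statement of the main results

### 2.1. The model

Let $h$ be a self-adjoint, translation invariant operator on $\ell^2(\mathbb Z^3,\mathbb C^m)$, of range at most $R_0\ge1$, whose spectrum does not meet $(-g,g)$. Let $\nu$ be its number of negative bands.

For $L\ge10R_0$, set $\Lambda=(\mathbb Z/L\mathbb Z)^3$ and $\mathbb T=(\mathbb R/L\mathb Z)^3$. Distances are taken in the maximum norm, so balls are cubes. On the fermionic Fock space over $\ell^2(\Lambda,\mathbb C^m)$, let $H_0=\sum h_{xy}a_x^*a_y$. Orbital indices are suppressed, and $a^\#$ stands for $a$ or $a^*$. We denote by $n_x$ the number of electrons at $x$, and set
$$q_x=n_x-\nu,\qquad q(f)=\sum_xf(x)q_x.$$

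Let $P$ be the negative spectral projector of $h$ on $\Lambda$, let $\Omega_0$ be the ground state of $H_0$, and let
$$\mathcal N=\sum(1-P)_{xy}a_x^*a_y+\operatorname{Tr}P-\sum P_{xy}a_x^*a_y$$
count particles and holes. Then $H_0-\langle\Omega_0,H_0\Omega_0\rangle\ge g\mathcal N$ and $\mathcal N\ge1-|\Omega_0\rangle\langle\Omega_0|$.

An operator is *neutral* if it commutes with the total particle number. An *interaction of range $s$ and strength $\delta$* is the sum of all the translates of a neutral self-adjoint operator of norm at most $\delta$ supported in $B(0,s)$.

### 2.2. Stability of the gap

**Theorem 2.1 (Stability of the gap).** *There exists $\lambda_c>0$, depending only on $h$ and $R_0$, with the following property. For any $L\ge10R_0$, any $0\le\lambda\le\lambda_c$ and any interaction $\Phi$ of range $R_0$ and strength $\lambda_c$, the operator (1) has a unique ground state in Fock space. This state has $\nu L^3$ electrons, and the rest of the spectrum lies at least $g/2$ above its energy.*

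The theorem covers both neutral and charged excitations, and makes no assumption on the topology of the bands. The sign of $\lambda$ matters. If $\lambda<0$ and $0<\nu<m$, packing the electrons into a slab gives an energy of order $-|\lambda|L^5$.

### 2.3. Decomposition into scales

We use a variant of the Fefferman-de la Llave formula (see [12]). Fix a real radial function $u\in C_c^\infty(B(0,1/4))$ with $\int u=0$, normalized so that $\int_0^\infty s\,\widehat u(sp)^2ds=4\pi/p^2$.

For $s\le L$, let $u_s=s^{-2}u(\cdot/s)$. For $L<s\le2L$, let $u_s$ be the function on $\mathbb T$ with Fourier coefficients
$$\widehat{u_s}(p)=\Big(\frac1{\log2}\int_L^\infty s'\,\widehat u(s'p)^2ds'\Big)^{1/2}.$$
Then $G_L=\int_0^{2L}u_s*u_s\,\frac{ds}s$, and the scales $s<1$ do not contribute on $\Lambda\setminus\{0\}$. Moreover $u_s$ is supported in $B(0,s)$, and $|\nabla^ju_s|\le C_js^{-2-j}$.

For $\beta=(\ell_\beta,z_\beta)\in[1,2L]\times\mathbb T$, we define the *field*
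$$E_\beta=q(u_\beta),\qquad u_\beta=u_{\ell_\beta}(\cdot-z_\beta),\qquad d\beta=\frac{d\ell_\beta}{\ell_\beta}dz_\beta.$$
The fields commute and $\|E_\beta\|\le C\ell_\beta$. We have
$$\sum_{x\ne y}G_L(x-y)q_xq_y=\int E_\beta^2\,d\beta-w_0\sum_xq_x^2,\qquad0\le w_0\le C.\tag2$$

To each scale $\ell\in[1,2L]$ we attach the quantities
$$\mathfrak L=1+\log\ell,\quad M=e^{\mathfrak L^{1/40}},\quad T=\mathfrak L^{1/10},\quad r=\ell^{1/6},\quad r_2=r^{1/200},\quad r_1=r_2^{1/2},\quad r_0=r_2^{1/4}.$$

The induction requires a larger class of Hamiltonians. Let $0<\varepsilon,\lambda\le1$. Let $s\mapsto\Phi_s$ be a piecewise continuous family of interactions of range $R_0s^{1/4}$ and strength $2\varepsilon s^{-25}$. The family is *admissible at scale $\ell$* if its strength is $\varepsilon s^{-25}$ for $s\le2r_2^4$. It is then admissible at all smaller scales. We set
$$H_s=H_0+\frac\lambda2\int_{\ell_\beta\le s}E_\beta^2\,d\beta+\int_1^s\Phi_{s'}\frac{ds'}{s'},\qquad1\le s\le 2L.$$
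Thus $H_1=H_0$. We write $e_sL^3$ for the ground state energy of $H_s$, $\langle\cdot\rangle_s$ for the ground state expectation, and $\tau^s_t(A)=e^{itH_s}Ae^{-itH_s}$.

**Theorem 2.2.** *There exist $\varepsilon,\lambda_0>0$, independent of $L$, such that for $\lambda\le\lambda_0$, $\ell\in[1,2L]$ and any family admissible at scale $\ell$, there is a neutral unitary $U_\ell$ with*
$$U_\ell^*H_\ell U_\ell-e_\ell L^3\ge\frac g2\,\mathcal N,$$
*and $U_\ell\Omega_0$ is a ground state of $H_\ell$.*

By (2), Theorem 2.1 follows for $\lambda>0$ by taking $\ell=2L$ and $\Phi_s=(\Phi-\frac\lambda2w_0\sum q_x^2)/\log2$ for $s\le2$, with $\Phi_s=0$ otherwise. The proof is unchanged when $\lambda=0$.

Throughout, $c,C>0$ depend only on $h$, $R_0$ and $u$. The letter $X$ denotes any quantity bounded by $C\exp(C\mathfrak L^{3/5})$, hence by any positive power of $\ell$ when $\ell$ is large. The threshold $\ell_0$ is a large constant which may depend on $\varepsilon$, but not on $\lambda$ or $L$.

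## 3. Propagation estimates

Fix $\ell$ and let $s\le\ell$. The short-range part of $H_s$ is a sum $\sum_Qh_Q$ of neutral operators supported in cubes $Q$ of side at most $Cs^{1/4}$, with $\sup_x\sum_{Q\ni x}|Q|^9\|h_Q\|\le C$. Writing differences of $f$ as sums along fixed paths in $Q$, we obtain the continuity equation
$$i[H_s,q(f)]=\sum_b\nabla_bf\;j_b .\tag3$$
The sum runs over bonds. The currents $j_b$ are self-adjoint and translation covariant, and $j_b$ is a sum over $Q\supset b$ of neutral terms of norm at most $C|Q|\|h_Q\|$.

We say that $B$ has *slope* $\sigma$ in either of two cases:

- $B=q(f)$ with $|\nabla_bf|\le\sigma$;
- $B=\sum_QO_Q$, where $O_Q$ is neutral, supported in $Q$, and $\sup_x\sum_{Q\ni x}|Q|^7\|O_Q\|\le\sigma$.

For instance, $E_\beta$ has slope $C\ell_\beta^{-3}$. An *evolution* is a composition of at most two maps $\tau_t^s$ with $s\le\ell$ and $|t|\le2T$.

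**Proposition 3.1.** *Let $A$ be neutral and supported in a cube $Q$, with $|Q|^6\|A\|\le1$, and let $v=C\sqrt{\mathfrak L}$.*

*(i) For $s\le\ell$, $\ell_\beta\ge s$ and $t\in\mathbb R$,*
$$\|[a_y^\#,\tau^s_t(A)]\|\le C\mathfrak L\,e^{v|t|-d(y,Q)/s},\tag4$$
$$\|[E_\beta,\tau_t^s(A)]\|\le C\ell_\beta^{-3}e^{v|t|-2d(z_\beta,Q)/\ell_\beta}.\tag5$$

*(ii) Let $n\le3$, let $B_i$ have slope $\sigma_i$, and let $\mathsf T_i$ be evolutions. Then*
$$\big\|[\mathsf T_1B_1,[\dots,[\mathsf T_nB_n,\mathsf T_0A]]]\big\|\le X\sigma_1\cdots\sigma_n.\tag6$$
*The same bound holds if $A$ is a field of scale at most $\ell$.*

*Proof.* Given operators $B_1,\dots,B_n$, let $\mathsf n_i$ be the matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ acting on the $i$-th factor of $(\mathbb C^2)^{\otimes n}$. Set
$$S=\prod_i(1+B_i\otimes\mathsf n_i),\qquad\pi(A)=S(A\otimes1)S^{-1},\qquad D(A)=\pi(A)-A\otimes1.$$
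The coefficients of $D(A)$ are the nested commutators of $A$ with ordered subfamilies of the $B_i$, and $\|D(A)\|$ is equivalent to the largest of their norms. A *hopping operator* is an operator $Y=a_x^*a_y$ with $x,y$ equal or adjacent, and with any orbital indices.

**Step 1.** *If $\|D(Y)\|\le\delta\le1$ for all hopping operators in $Q$, then $\|D(A)\|\le C|Q|^6\|A\|\delta$ for every neutral $A$ supported in $Q$.*

Let $G$ be the group of Fock space unitaries induced by the unitaries of $\ell^2(Q,\mathbb C^m)$. Its representations on the sectors of fixed particle number in $Q$ are irreducible and inequivalent. Hence $G$ spans the neutral operators supported in $Q$.

Using Givens rotations along a path through all the orbitals of $Q$, each $V\in G$ is a product of at most $C|Q|^2$ factors $e^{iZ}$, with $Z$ a self-adjoint combination of hopping operators and $\|D(Z)\|\le C\delta$. After dividing all the $B_i$ by a large multiple of $|Q|^2$, we therefore have $\|D(V)\|\le\delta/2$ on $G$.

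The Haar average $S_0=\int_G\pi(V)V^*dV$ then satisfies $\|S_0-1\|\le\delta/2$ and $\pi(V)S_0=S_0V$. So $\pi(A)=S_0AS_0^{-1}$, and $\|D(A)\|\le C\delta\|A\|$. Undoing the rescaling costs at most $C|Q|^{2n}$.

**Step 2.** *Time evolution.* For $Y=a_x^*a_y$ we have $[E_\beta,Y]=(u_\beta(x)-u_\beta(y))Y$. Hence $[H_s,Y]=K_+Y-YK_-$, where
$$K_\pm=\sum_{Q\cap\{x,y\}\neq\emptyset}h_Q\pm\frac\lambda2\int_{\ell_\beta\le s}(u_\beta(x)-u_\beta(y))E_\beta\,d\beta.$$
With $Y_t=\tau_t^s(Y)$ and $K_{\pm,t}=\tau^s_t(K_\pm)$, this gives
$$-i\partial_tD(Y_t)=K_{+,t}D(Y_t)-D(Y_t)K_{-,t}+D(K_{+,t})\pi(Y_t)-\pi(Y_t)D(K_{-,t}).$$
The first two terms preserve the norm, because $K_\pm$ are self-adjoint.

Let $\delta_1(t)=\sup_Y\|D(Y_t)\|$ and $\delta_2(t)=\sup_{\ell_\beta\le\ell}\|D(\tau_t^sE_\beta)\|$. Note that $\int|\nabla_bu_\beta|dz_\beta\le C$ and $\sum_b|\nabla_bu_\beta|\le C$. By Step 1 and (3), as long as $\delta_1\le1$,
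$$\delta_1(t)\le\delta_1(0)+C\int_0^t(\delta_1+\mathfrak L\delta_2),\qquad\delta_2(t)\le\delta_2(0)+C\int_0^t\delta_1.$$
Thus $\delta_1+\sqrt{\mathfrak L}\,\delta_2$ grows at most like $e^{v|t|}$. The same weighting of two components is used for the Vlasov-Poisson equation in [19].

**Step 3.** *Proof of (i).* For $n=1$ the estimates are homogeneous in $B_1$, so the restriction $\delta_1\le1$ is irrelevant. Keep only the fields of scale at most $s$. All the terms in Step 2 then have range $Cs$. We may therefore insert in the suprema any weight that varies by a bounded factor over that distance.

The choice $B_1=a_y^\#$, with the weight $e^{-|\cdot-y|/s}$, gives (4). The choice $B_1=E_\beta$, with the weight $\ell_\beta^{-3}e^{-2|\cdot-z_\beta|/\ell_\beta}$, gives (5), since $\delta_2(0)=0$.

**Step 4.** *Proof of (ii).* Call $\delta_1(0)+\delta_2(0)$ the size of the tuple $(B_i)$. As long as the size stays below $1$, two operations are under control.

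- Applying an evolution or its inverse to all the $B_i$ multiplies the size by at most $X$. This follows from Step 2, since $vT\le C\mathfrak L^{3/5}$.
- Appending an operator $B$ of slope $\sigma$ adds at most $C\sigma$. Indeed, the new term in $D(A)$ is $\pi([B,A])$. When $A$ is a hopping operator or a field, $[B,A]$ is a sum of neutral local terms $O_Q'$ with $\sum|Q|^6\|O'_Q\|\le C\sigma$, and Step 1 applies.

The tuple $(\mathsf T_0^{-1}\mathsf T_iB_i)$ is built by a bounded number of these operations. Dividing each $B_i$ by $X\sigma_i$, with $X$ large enough, keeps the size below $1$. Step 1 then gives (6). ∎

## 4. Fluctuations and local energy

In Sections 4 and 5 we fix $\ell$ and a family admissible at scale $\ell$, and we assume:

**(A)** For every $s\le\ell$, $H_s$ has a simple ground state with gap at least $g/4$. If $\ell\ge\ell_0$, the conclusion of Theorem 2.2 holds at scale $r$ for all families admissible at that scale.

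The ground states are then translation invariant. By continuity in $s$ they have $\nu L^3$ electrons, so $\langle q_x\rangle_s=0$.

**Lemma 4.1.** *For $s\le\ell$ and $\rho=s^{3/2}E_{s,z}$, we have $\langle e^{c|\rho|}\rangle_s\le C$. Moreover $|e_\ell-e_s|\le Cs^{-3}$.*

*Proof.* We follow the argument of Aida and Stroock [1]. Let $F=e^{\xi\rho}$ with $|\xi|\le1$. Since $F$ commutes with the fields,
$$\frac g4\operatorname{Var}(F)\le\frac12\langle[F,[H_s,F]]\rangle_s=-\frac12\sum_Q\langle F(Fh_QF^{-1}+F^{-1}h_QF-2h_Q)F\rangle_s.$$
In the bracket, $\rho$ can be replaced by an operator of norm at most $C|Q|^{4/3}s^{-3/2}\le C$. The bracket therefore has norm at most $C\xi^2|Q|^{8/3}s^{-3}\|h_Q\|$, and it vanishes unless $Q$ meets $B(z,s)$.

It follows that $(1-C\xi^2)\langle e^{2\xi\rho}\rangle_s\le\langle e^{\xi\rho}\rangle_s^2$. Iterating and using $\langle\rho\rangle_s=0$ gives the first claim. The Feynman-Hellmann formula then gives $|s\,\partial_se_s|\le Cs^{-3}$. ∎

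From now on, and until the end of Section 5, $\ell\ge\ell_0$. The next lemma is a form of the clustering argument of [14].

**Lemma 4.2.** *Let $H'$ have a simple ground state with gap at least $g/4$, and let $\tau'$ be its dynamics. Let $A$ be self-adjoint, with $\|[A,\tau'_tA]\|\le K$ for $0\le t\le T$ and $\|[A,[H',A]]\|\le K\ell^C$. Then the ground state variance of $A$ is at most $C\mathfrak LK$.*

*Proof.* Let $\mu$ be the measure of excitation energies of $(A-\langle A\rangle)\Omega$, where $\Omega$ is the ground state. Then $\langle[A,\tau'_tA]\rangle=2i\int\sin(\omega t)d\mu(\omega)$. Since $\int_0^\infty\sin(\omega t)e^{-t}dt/t=\arctan\omega$,
$$\arctan(g/4)\operatorname{Var}(A)\le\int_0^T\min(K,K\ell^Ct)\frac{dt}t+e^{-T}\operatorname{Var}(A).$$
The last term is absorbed because $\ell$ is large. ∎

Fix $z\in\mathbb T$ and set
$$\omega(x)=\ell^{-3}e^{-|x-z|/(\ell\mathfrak L)},\qquad\operatorname{Av}(A)=\frac{\sum_x\omega(x)A_x}{\sum_x\omega(x)}.$$
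Write $H_s=\sum_xh^s_x$ in a translation covariant way, assigning to $x$ the fields with $z_\beta\in x+[0,1)^3$. The *local energy density* is
$$\mathcal E=\operatorname{Av}(h^\ell)-e_\ell+C_0r^{-3}.$$

**Lemma 4.3.** *For a suitable constant $C_0$, we have $\mathcal E\ge0$ and*
$$\lambda\int_{r_1<\ell_\beta\le\ell}\omega(z_\beta)E_\beta^2\,d\beta\le X(\mathcal E+r_1^{-3}).\tag7$$
*For any interaction $O=\sum O_x$ of range $r_2$ and strength $1$,*
$$\operatorname{Av}(O)\le\langle O_0\rangle_r+r\mathcal E+Xr^{-3/4}.\tag8$$

*Proof.* Let $H'=\sum h'_x$ be translation invariant, with terms of range $Cr$ and norm at most $Cr^2$, and with a simple ground state of energy $e'L^3$. Replace this ground state inside a cube $Q$ by an arbitrary even state. The variational principle gives
$$\sum_{x\in Q}h'_x\ge e'|Q|-Cr^2|\partial Q|,$$
where $\partial Q$ is a boundary layer of width $Cr$. As $\omega$ is a superposition of indicator functions of cubes, we obtain
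$$\operatorname{Av}(h')\ge e'-Cr^3/\ell=e'-Cr^{-3}.\tag9$$

For $s\le r$, the difference $H_\ell-H_s$ consists of squares of fields and of short-range terms of total strength $Cs^{-3}$. By (9) and Lemma 4.1, $\operatorname{Av}(h^\ell)-e_\ell+Cs^{-3}$ dominates the average of these squares. The case $s=r$ gives $\mathcal E\ge0$, and the case $s=r_1$ gives (7).

For (8), let $0\le\kappa\le1/r$, and add $-\kappa O/\log2$ to $\Phi_s$ for $s\in[r_2^4,2r_2^4]$. The added strength is at most $Cr_2^{-200}\le\varepsilon s^{-25}$. The new family is admissible at scale $r$, because its modified part lies above the threshold attached to that scale. By (A), $H_r-\kappa O$ has a simple ground state with gap at least $g/2$.

The operator $O$ has slope $Cr_2^{24}$. By (6) and Lemma 4.2, its variance in this ground state is at most $Xr_2^{42}L^3$. By second order perturbation theory, the second derivative in $\kappa$ of the energy per site is therefore at least $-Xr_2^{42}$. Applying (9) to $H_r-\kappa O$, we find
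$$\kappa\big(\operatorname{Av}(O)-\langle O_0\rangle_r\big)\le\operatorname{Av}(h^r)-e_r+Cr^{-3}+X\kappa^2r_2^{42}\le\mathcal E+Cr^{-3}+X\kappa^2r_2^{42}.$$
Taking $\kappa=1/r$ gives (8). ∎

Let $j_b$ now denote the currents of $H_{r_1}$. Let $\bar j_b$ be the mean of $j_{b'}$ over the translates $b'$ of $b$ by at most $r_0$. It has slope $Cr_0^{-3}$. We write $j_b(t)$ and $\bar j_b(t)$ for the evolutions under $\tau^{r_1}$, and $x_b$ for the initial point of $b$.

**Lemma 4.4.** *Let $f$ be real with $|\nabla f|\le1$, let $|t|\le2T$, and let $\Xi_b=i[q(f(\cdot-x_b)),\bar j_b(t)]$. For any unit vector $\psi$,*
$$\sum_b\omega(b)\|(\Xi_b-\langle\Xi_b\rangle_r)\psi\|\le X\big(r_0^{-1}+(r\langle\mathcal E\rangle_\psi)^{1/2}\big).$$

*Proof.* By (6), $\|\Xi_b\|\le X$. By the Jacobi identity, $[\Xi_b,\tau^r_{t'}\Xi_b]$ is a sum of two nested commutators of the form (6), with $n=3$ and slopes $1$, $1$ and $Cr_0^{-3}$. Its norm is thus at most $Xr_0^{-3}$ for $|t'|\le T$.

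By (4), and since $r_2=r_1^2$, the operator $\Xi_b$ is within $\ell^{-10}$ of its tracial conditional expectation $\Xi'_b$ on $B(x_b,r_2)$. Lemma 4.2 then gives $\langle(\Xi'_b-\langle\Xi_b\rangle_r)^2\rangle_r\le Xr_0^{-3}$. For each of the three directions of bonds, we apply (8) to $(\Xi_b'-\langle\Xi_b\rangle_r)^2/X^2$. The Cauchy-Schwarz inequality concludes the proof. ∎

## 5. Dielectric response of excited states

In this section $\tau=\tau^\ell$, $\Omega$ is the ground state of $H_\ell$, and
$$\rho=\ell^{3/2}E_{\ell,z},\qquad\rho_t=\tau_t(\rho),\qquad\mathcal E_t=\tau_t(\mathcal E).$$

### 5.1. Commutation relations

**Theorem 5.1 (Dielectric response).** *Let $|t_1|,|t_2|\le T$ and $Z=[\rho_{t_1},\rho_{t_2}]-\langle[\rho_{t_1},\rho_{t_2}]\rangle_\ell$. For unit vectors $\psi,\psi'$,*
$$|\langle\psi',Z\psi\rangle|\le X\big(r_0^{-1}+(r\mathcal D)^{1/2}\big),\qquad\mathcal D=\sum_{\phi\in\{\psi,\psi'\}}\Big(\langle\mathcal E_{t_2}\rangle_\phi+\int_{-T}^T\langle\mathcal E_t\rangle_\phi\,dt\Big).$$

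*Proof.* We shift the origin of time to $t_2$, and treat the case $t_1\ge t_2$, the other being symmetric. All the fields below have scale in $[r_1,\ell]$.

**Step 1.** *The dielectric equation.* Let $\alpha_0=(\ell,z)$ and $B=\ell^3E_{\alpha_0}$, which has slope $C$. Define
$$\eta_\alpha(t)=i[B,\tau_tE_\alpha],\qquad\chi_{\beta\alpha}(t)=i[E_\beta,\tau^{r_1}_tE_\alpha],\qquad\bar\chi=\langle\chi\rangle_r,\qquad\chi^\circ=\chi-\bar\chi.$$
Then $\eta_{\alpha_0}(t)=i[\rho,\rho_t]$, and $\|\eta_\alpha(t)\|\le X$ by (6).

Let $\Phi_>=\int_{r_1}^\ell\Phi_s\,ds/s$, and write $A\circ A'=\frac12(AA'+A'A)$. Duhamel's formula reads
$$\tau_tE_\alpha=\tau_t^{r_1}E_\alpha+\int_0^t\tau_{t'}\Big(\lambda\int E_\beta\circ\chi_{\beta\alpha}(t-t')\,d\beta+i[\Phi_>,\tau^{r_1}_{t-t'}E_\alpha]\Big)dt'.$$
Taking the commutator with $B$, we get
$$((1+\mathcal L)\eta)_\alpha=\ell^3\bar\chi_{\alpha_0\alpha}+\mathcal R_\alpha,\qquad(\mathcal L\eta)_\alpha(t)=-\lambda\int_0^t\!\!\int\bar\chi_{\beta\alpha}(t-t')\eta_\beta(t')\,d\beta\,dt'.\tag{10}$$
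The dielectric operator $\mathcal L$ has a scalar kernel. The remainder is $\mathcal R=\mathcal R^1+\mathcal R^2+\mathcal R^3$, with
$$\mathcal R^1_\alpha(t)=\ell^3\chi^\circ_{\alpha_0\alpha}(t)+\lambda\int_0^t\!\!\int\eta_\beta(t')\circ\tau_{t'}\chi^\circ_{\beta\alpha}(t-t')\,d\beta\,dt',$$
$$\mathcal R^2_\alpha(t)=\lambda\int_0^t\!\!\int\tau_{t'}E_\beta\circ i[B,\tau_{t'}\chi_{\beta\alpha}(t-t')]\,d\beta\,dt',$$
$$\mathcal R^3_\alpha(t)=-\int_0^t[B,\tau_{t'}[\Phi_>,\tau^{r_1}_{t-t'}E_\alpha]]\,dt'.$$

**Step 2.** *Inversion of $1+\mathcal L$.* We use the measure $d\mu(\alpha)=\delta_{\alpha_0}+\omega(z_\alpha)d\alpha$. It satisfies
$$\int|\nabla_bu_\alpha|\,d\mu(\alpha)\le C\mathfrak L\,\omega(b).\tag{11}$$
By (3),
$$\chi_{\beta\alpha}(t)=\int_0^t\sum_b\nabla_bu_\alpha\;i[E_\beta,j_b(t')]\,dt'.\tag{12}$$
Combining (5), (11) and (12) gives
$$\int|\bar\chi_{\beta\alpha}(t)|\,d\mu(\alpha)\le C\mathfrak L\,te^{vt}\,\omega(z_\beta).$$
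Let $v'=v+2\sqrt{C\mathfrak L}$. Then $\mathcal L$ has norm at most $1/4$ for the norm $\sup_te^{-v't}\|\cdot\|_{L^1(\mu)}$. Since $e^{2v'T}\le X$, the operator $(1+\mathcal L)^{-1}$ has norm at most $X$ on $L^\infty([0,t_1-t_2],L^1(\mu))$.

We apply this to $\langle\psi',\eta\psi\rangle-\langle\psi',\psi\rangle\langle\eta\rangle_\ell$, for which the scalar source in (10) cancels. As $\langle\mathcal E\rangle_\ell=C_0r^{-3}$, it suffices to prove that, for all $\psi,\psi'$,
$$\int|\langle\psi',\mathcal R_\alpha(t)\psi\rangle|\,d\mu(\alpha)\le X\big(r_0^{-1}+(r\mathcal D)^{1/2}\big).\tag{13}$$

**Step 3.** *The remainder.* The operator $\Phi_>$ has slope $C/r_1$, so $\|\mathcal R^3_\alpha\|\le X/r_1$ by (6).

In the other two terms we insert (12) and use (11). Call the pair $(b,\beta)$ *close* if $|x_b-z_\beta|\le20\mathfrak L\ell_\beta$. By (5) and the bound $\|B\|\|E_\beta\|\le C\ell^5$, the other pairs contribute at most $X\ell^{-10}$. For close pairs, $\omega(b)$ and $\omega(z_\beta)$ are comparable.

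By (6), $\|[B,\tau_{t'}[E_\beta,j_b(t'')]]\|\le X\ell_\beta^{-3}$. The close pairs in $\mathcal R^2$ therefore contribute at most
$$X\lambda\int_0^t\!\!\int\omega(z_\beta)\big(\|\tau_{t'}(E_\beta)\psi\|+\|\tau_{t'}(E_\beta)\psi'\|\big)d\beta\,dt'.$$
By (7), this is at most $X(\mathcal D+r_1^{-3})^{1/2}$.

For $\mathcal R^1$, we bound $\|\eta_\beta\|$ by $X$ and let $\chi^\circ$ act on $\psi$ or $\psi'$. The function $\nabla_bu_\alpha$ varies by at most $Cr_0\ell_\alpha^{-4}$ over the distance $r_0$. Hence replacing $j_b$ by $\bar j_b$ in (12) costs at most $Xr_0/r_1=X/r_0$ in (13).

Next, expand $u_\beta$ in a Fourier series on $\mathbb T$. The moduli $|c_p|$ of its coefficients do not depend on $z_\beta$, and $\sum_p|p||c_p|\le C\ell_\beta^{-3}$. The constant term drops out by neutrality. Thus $i[E_\beta,\bar j_b(t')]$ is a combination of the operators $\Xi_b$ of Lemma 4.4 with $f(y)=\cos(p\cdot y)/|p|$ and $f(y)=\sin(p\cdot y)/|p|$, with coefficients bounded by $|p||c_p|$.

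The factor $\ell_\beta^{-3}$ compensates the volume $C\mathfrak L^3\ell_\beta^3$ of the points $z_\beta$ close to $b$. In the first term of $\mathcal R^1$ it compensates the factor $\ell^3$. Lemma 4.4, applied to the time-evolved vectors $\psi$ and $\psi'$, now gives (13). ∎

### 5.2. The zero-point energy

Let $\zeta$ be an even probability density supported in $[-g/100,g/100]$, with $|\widehat\zeta(t)|\le Ce^{-|t|^{2/3}}$. Such functions exist by [16]. Let $k$ be the positive multiple of $\widehat\zeta^{\,2}*e^{-(1+t^2)^{1/4}}$ with $\int k^2=1$. Then
$$ce^{-|t|^{1/2}}\le k(t)\le Ce^{-|t|^{1/2}},\qquad|k'|\le k,\qquad\operatorname{supp}\widehat k\subset[-g/50,g/50].$$
With $w(t)=\operatorname{sgn}(t)\int_{|t|}^\infty k^2$, we define
$$\mathcal F(A)=\int k(t)^2\tau_t(A)\,dt,\qquad\mathcal I(A)=\int w(t)\tau_t(A)\,dt.$$
The map $\mathcal F$ preserves positivity. By an integration by parts and by the gap,
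$$A+i[H_\ell,\mathcal I(A)]=\mathcal F(A),\qquad\mathcal F(A)\Omega=\langle A\rangle_\ell\,\Omega.\tag{14}$$
These definitions, and (14), also make sense for $\ell<\ell_0$.

**Proposition 5.2.** *Let $\theta=\min(\rho^2,M)$ and $\mathcal P=r^{5/2}(\mathcal F(\mathcal E)-C_0r^{-3})$. Then $\mathcal P\Omega=0$ and*
$$\mathcal F(\theta)-\langle\theta\rangle_\ell+\mathcal P\ge-CM^{-79}.$$

*Proof.* Let $\psi$ be a unit vector. We have $\mathcal P\ge-C_0r^{-1/2}$ and $\mathcal F(\theta)\ge0$. So there is nothing to prove if $r^{5/2}\langle\mathcal F(\mathcal E)\rangle_\psi\ge\langle\theta\rangle_\ell$. By Lemma 4.1, we may therefore assume that
$$\int_{-T}^T\langle\mathcal E_t\rangle_\psi\,dt\le Xr^{-5/2}.\tag{15}$$
This inequality also holds for $\Omega$. It remains to show that $\langle\mathcal F(\theta)\rangle_\psi\ge\langle\theta\rangle_\ell-CM^{-79}$.

**Step 1.** *Truncation.* Let $n=80$ and
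$$\vartheta(x)=xe^{-(x^2/M)^n},\qquad A=\vartheta(\rho),\qquad\mathsf p_j=\min((\rho^2/M)^j,1).$$
Then
$$cM\mathsf p_{n+1}\le\theta-A^2\le CM\mathsf p_{n+1},\tag{16}$$
and
$$|\vartheta'(\rho)-1|+|\vartheta'(\rho)-1|^2+\sum_{j=2}^n|\vartheta^{(j)}(\rho)|^2\le C\mathsf p_n.\tag{17}$$
By Lemma 4.1, the quantities $\langle\mathsf p_n\rangle_\ell$, $\langle\theta-A^2\rangle_\ell$ and $|\langle A\rangle_\ell|$ are all at most $CM^{-n}$.

**Step 2.** *The commutator of the truncated fields.* Let $|t_1|,|t_2|\le T$ and write $[\rho_{t_1},\rho_{t_2}]=i\varkappa+Z$, with $Z$ as in Theorem 5.1. The number $\varkappa$ is real, and $|\varkappa|\le C$ by Lemma 4.1.

Let $V_j(s)=e^{is\xi_j\rho_{t_j}}$ and $V_j=V_j(1)$. The derivative in $s$ of $e^{-i\varkappa\xi_1\xi_2(1-s)}V_1(s)V_2V_1(1-s)$ is, up to a phase,
$$\xi_1\xi_2\int_0^1V_1(s)V_2(s')\,Z\,V_2(1-s')V_1(1-s)\,ds'.$$
By (6) and $\|E_\beta\|\le C\ell$, we have $\|[\rho_{t_j},\mathcal E_t]\|\le X\ell^{-1/2}$. So applying $V_j(s)$ to a vector changes the expectation of $\mathcal E_t$ by at most $X|\xi_j|\ell^{-1/2}$. Theorem 5.1 and (15) then give
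$$|\langle V_1V_2-e^{-i\varkappa\xi_1\xi_2}V_2V_1\rangle_\psi|\le|\xi_1\xi_2|(1+|\xi_1|+|\xi_2|)\Delta(t_2),$$
where $\Delta(t)=X(r_0^{-1}+(r\langle\mathcal E_t\rangle_\psi)^{1/2})$.

We integrate against $\widehat\vartheta(\xi_1)\widehat\vartheta(\xi_2)$ and expand the scalar exponential to order $n$. Since $\int|\xi|^j|\widehat\vartheta|\le C_jM^{(1-j)/2}$, we obtain
$$\langle[\tau_{t_1}A,\tau_{t_2}A]\rangle_\psi=\sum_{j=1}^n\frac{(i\varkappa)^j}{j!}\langle\vartheta^{(j)}(\rho_{t_2})\vartheta^{(j)}(\rho_{t_1})\rangle_\psi+O(M^{-n}+\Delta(t_2)).$$
By (17) and the Cauchy-Schwarz inequality,
$$|\langle[\tau_{t_1}A,\tau_{t_2}A]\rangle_\psi-i\varkappa|\le C\big(\langle\tau_{t_1}\mathsf p_n+\tau_{t_2}\mathsf p_n\rangle_\psi+M^{-n}+\Delta(t_2)\big).\tag{18}$$
The same bound holds for $\Omega$.

**Step 3.** *The uncertainty principle.* Let $\sigma$ be the convolution of $\zeta$ with $\operatorname{sgn}(E)\mathbf 1(|E|\le\ell^4)$. It is odd and $|\sigma|\le1$. Its inverse Fourier transform $S$ is odd, and
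$$|S(t)|\le C\min(\ell^4,|t|^{-1})e^{-|t|^{2/3}}.$$
Hence $\|S\|_{L^1}\le C\mathfrak L$ and $|S|*k\le C\mathfrak Lk$.

Let $\widehat F$ be the Fourier transform of $F(t)=k(t)\tau_t(A)\psi$, and set
$$\mathcal Q(\psi)=\frac1{2\pi}\int\sigma\|\widehat F\|^2=\frac12\iint k(t_1)k(t_2)S(t_1-t_2)\langle[\tau_{t_1}A,\tau_{t_2}A]\rangle_\psi\,dt_1dt_2.$$
By Plancherel's theorem, $\mathcal Q(\psi)\le\langle\mathcal F(A^2)\rangle_\psi$.

For the ground state this is almost an equality. Indeed, $\mathcal Q(\Omega)$ is the integral of $\sigma*|\widehat k|^2/2\pi$ against the measure of excitation energies of $A\Omega$. This function vanishes at $0$, equals $1$ on $[g/4,\ell^4/2]$, and is bounded by $1$ in absolute value. The first moment of the measure is at most $\|A\|\|[H_\ell,A]\|\le CM\ell^3$. Therefore
$$\mathcal Q(\Omega)\ge\langle A^2\rangle_\ell-\langle A\rangle_\ell^2-CM/\ell\ge\langle\theta\rangle_\ell-CM^{-n}.$$

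We now compare $\mathcal Q(\psi)$ with $\mathcal Q(\Omega)$. The region where $|t_1|>T$ or $|t_2|>T$ contributes at most $CM\mathfrak Le^{-\sqrt T/2}\le CM^{-n}$. Elsewhere we use (18). By (15), the terms containing $\Delta$ contribute at most $X/r_0$. So
$$\mathcal Q(\psi)\ge\mathcal Q(\Omega)-C\mathfrak L\big(\langle\mathcal F(\mathsf p_n)\rangle_\psi+M^{-n}\big).$$
Finally, $C\mathfrak L\,\mathsf p_n\le cM\mathsf p_{n+1}+C\mathfrak L(C\mathfrak L/M)^n$ for large $\ell$. Together with (16), this gives
$$\langle\mathcal F(\theta)\rangle_\psi\ge\mathcal Q(\psi)+cM\langle\mathcal F(\mathsf p_{n+1})\rangle_\psi\ge\langle\theta\rangle_\ell-CM^{1-n}.\qquad∎$$

## 6. Proof of Theorem 2.2 (Stability of the gap)

An even operator $A$ is *localized at $z$ on scale $\ell$* if $\|A\|\le C\ell^C$ and
$$\|[A,a_y^\#]\|\le C\ell^C\exp\big(-(|y-z|/\ell\mathfrak L)^{1/3}\big)\quad\text{for all }y.$$
This property is preserved by sums and products.

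Let $A$ be neutral, supported within $C\ell$ of $z$, with $\|A\|\le C\ell^C$. Then its time averages against functions bounded by $Ce^{-|t|^{1/2}}$ are localized. To see this, use (4) for $|t|\le|y-z|/(2v\ell)$ and the trivial bound otherwise. In particular $\mathcal F(A)$ and $\mathcal I(A)$ are localized, and by summation so is $\mathcal P$.

We need three lemmas, whose proofs are postponed until the end of the section. The first one is where positivity replaces smallness.

**Lemma 6.1.** *Assume (A). Let $V\ge0$ be neutral and supported in $B(z,\ell)$, with $\|V\|\le C\ell^C$ and $\|V\Omega\|\le1$. Then there is a neutral self-adjoint $K$ with $\|K\|\le C$ such that $W=V+i[H_\ell,K]-\langle V\rangle_\ell$ satisfies $W\Omega=0$ and $W\ge-C$. Both $K$ and $W$ are localized at $z$ on scale $\ell$.*

**Lemma 6.2.** *For $s\le\ell$, let $K_{s,z}$ be self-adjoint and localized at $z$ on scale $s$, with $\|K_{s,z}\|\le CM(s)$. Let $U_s$ solve*
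$$s\,\partial_sU_s=i\mathcal K_sU_s,\qquad U_1=1,\qquad\mathcal K_s=\int_{\mathbb T}K_{s,z}\frac{dz}{s^3}.$$
*If $W$ is localized at $z$ on scale $\ell$, then*
$$\|[U_\ell^*WU_\ell,a_y^\#]\|\le\exp\big(CM^8-(|y-z|/C\ell M)^{1/3}\big).$$

**Lemma 6.3.** *Let $W_z$, $z\in\mathbb T$, be even and self-adjoint, with $W_z\Omega_0=0$ and $W_z\ge-1$. Assume that $\|[W_z,a_y^\#]\|\le Ke^{-(|y-z|/R)^{1/3}}$, where $K\ge2R\ge2$. Then*
$$\int_{\mathbb T}W_z\,dz\ge-C(R\log^3K)^3\,\mathcal N.$$

*Proof of Theorem 2.2.* We argue by induction on the dyadic interval containing the final scale. Since $r\le\ell/2$ for $\ell\ge\ell_0$, the second half of (A) is the induction hypothesis.

Fix an admissible family, and let $[1,\ell_*]$ be the largest interval, up to the final scale, on which the ground state is simple with gap at least $g/4$. We prove the conclusion on this interval. The gap at $\ell_*$ is then at least $g/2$, so by continuity $\ell_*$ is the final scale.

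**Step 1.** *The flow.* Let $\ell\le\ell_*$, and add an index $z$ to the operators $\rho$, $\theta$, $\mathcal E$ and $\mathcal P$ of Sections 4 and 5. We have
$$\ell\,\partial_\ell H_\ell=\int_{\mathbb T}\Big(\frac\lambda2\theta_z+\frac\lambda2V_z+\Phi'_z\Big)\frac{dz}{\ell^3},\qquad V_z=\rho_z^2-\theta_z\ge0.$$
Here $\Phi'_z$ is $\ell^3$ times the term of $\Phi_\ell$ attached to the cell containing $z$. Thus $\|\Phi'_z\|\le2\varepsilon\ell^{-22}$.

By Lemma 4.1, $\|V_z\Omega\|\le CM^{-79}$. Lemma 6.1, applied to a multiple of $V_z$, yields operators $K'_z$ and $W'_z$ with $\|K'_z\|\le CM^{-79}$ and $W'_z\ge-CM^{-79}$. Define $\mathcal K_\ell$ and $U_\ell$ as in Lemma 6.2, with
$$K_{\ell,z}=\frac\lambda2\mathcal I(\theta_z)+\frac\lambda2K'_z+\mathcal I(\Phi'_z).$$
By (14) and the Feynman-Hellmann formula,
$$\ell\,\partial_\ell(H_\ell-e_\ell L^3)+i[H_\ell,\mathcal K_\ell]=\int_{\mathbb T}\Big(\frac\lambda2\big(\mathcal F(\theta_z)-\langle\theta_z\rangle_\ell\big)+\frac\lambda2W'_z+\mathcal F(\Phi'_z)-\langle\Phi'_z\rangle_\ell\Big)\frac{dz}{\ell^3}.\tag{19}$$
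The right side annihilates $\Omega$. Comparing with the derivative of the eigenvalue equation shows that the ground state projector $\mathsf P_\ell$ satisfies $\ell\,\partial_\ell\mathsf P_\ell=i[\mathcal K_\ell,\mathsf P_\ell]$. Hence $U_\ell\Omega_0$ is the ground state of $H_\ell$.

**Step 2.** *The differential inequality.* Set $\mathcal P_z=0$ for $\ell<\ell_0$. By Proposition 5.2 and Lemma 4.1, for all $\ell\le\ell_*$,
$$\mathcal F(\theta_z)-\langle\theta_z\rangle_\ell+\mathcal P_z\ge-C_1M^{-79},$$
where $C_1\ge1$ depends on $\ell_0$. By translation invariance, for $\ell\ge\ell_0$,
$$\int_{\mathbb T}\mathcal P_z\frac{dz}{\ell^3}=r^{5/2}\ell^{-3}(H_\ell-e_\ell L^3)\le\ell^{-2}(H_\ell-e_\ell L^3).$$

We add and subtract $\frac\lambda2\mathcal P_z$ in (19). Apart from the subtracted term, the integrand is then a sum of three operators. Each annihilates $\Omega$. After division by $\lambda C_1M^{-79}$, $C\lambda M^{-79}$ and $C\varepsilon\ell^{-22}$ respectively, each is bounded below by $-1$ and localized, with constants independent of $\varepsilon$ and $\ell_0$.

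We conjugate by $U_\ell$ and apply Lemmas 6.2 and 6.3, with $R=C\ell M$ and $\log K=CM^8$. This costs a factor $CM^{75}$. For $\widetilde H_\ell=U_\ell^*H_\ell U_\ell-e_\ell L^3$, we obtain
$$\ell\,\partial_\ell\widetilde H_\ell\ge-\lambda\ell^{-2}\widetilde H_\ell-C\big(\lambda C_1M^{-4}+\varepsilon\ell^{-22}M^{75}\big)\mathcal N.$$
All the coefficients are integrable on $[1,\infty)$ for the measure $d\ell/\ell$. Since $\widetilde H_1\ge g\mathcal N$, it follows that
$$\widetilde H_\ell\ge e^{-\lambda}(g-C\varepsilon-CC_1\lambda)\,\mathcal N.$$
We choose $\varepsilon$ small, then $\ell_0$ large, and finally $\lambda_0$ small. The right side is then at least $\frac g2\mathcal N$, which concludes the proof. ∎

*Proof of Lemma 6.1.* Let $B=\mathcal F(V^2)\ge0$. By (14), $B\Omega=\mathsf b\,\Omega$ with $\mathsf b\le1$. Set
$$\Pi=\frac{1+\mathsf b}{1+B},\qquad K_0=\mathcal I(V),\qquad K=K_0-(1-\Pi)K_0(1-\Pi).$$
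We have $\Pi\Omega=\Omega$, and $0\le\Pi\le2$ however large $B$ is.

Since $\int w^2/k^2<\infty$, the Cauchy-Schwarz inequality gives $K_0^2\le CB$ and $\mathcal F(V)^2\le B$. Hence $K_0\Pi$, $\mathcal F(V)\Pi$ and $K$ have norm at most $C$.

Write $\dot A=i[H_\ell,A]$. Then $\dot B=-\int(k^2)'\tau_t(V^2)dt$, so $\pm\dot B\le2B$. Therefore
$$\|K_0\dot\Pi\|\le2\,\|K_0(1+B)^{-1/2}\|\,\|(1+B)^{-1/2}\dot B(1+B)^{-1/2}\|\le C.$$
Using (14), we compute
$$V+\dot K=(1-\Pi)V(1-\Pi)+\big(\mathcal F(V)\Pi+\Pi\mathcal F(V)-\Pi\mathcal F(V)\Pi\big)+\dot\Pi K_0(1-\Pi)+(1-\Pi)K_0\dot\Pi.$$
The first term is non-negative and the others have norm at most $C$. So $W\ge-C$.

Since $K\Omega=K_0\Omega$, we have $\dot K\Omega=\dot K_0\Omega$, and $W\Omega=0$ by (14). Finally,
$$[a_y^\#,(1+B)^{-1}]=-(1+B)^{-1}[a_y^\#,B](1+B)^{-1},$$
so $\Pi$ is localized. The same then holds for $\dot\Pi$, $K$ and $W$. ∎

The last two proofs use the following observation. Let $\mathbb E_\varrho$ be the tracial conditional expectation on $B(z,\varrho)$. For even $A$, averaging over conjugations by the Majorana operators outside this ball gives $\|A-\mathbb E_\varrho A\|\le C\sum_{|y-z|>\varrho}\|[A,a_y^\#]\|$. Hence, if $\|[A,a_y^\#]\|\le Ke^{-(|y-z|/R)^{1/3}}$ with $K\ge2R\ge2$, then
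$$\|A-\mathbb E_{jR_*}A\|\le e^{-j^{1/3}}\quad\text{for all }j\ge1,\qquad R_*=CR\log^3K.\tag{20}$$

*Proof of Lemma 6.2.* Let $R_s=CsM(s)$. By (20), $K_{s,z'}=\sum_{j\ge1}K^j_{s,z'}$, where $K^j_{s,z'}$ is even, self-adjoint, supported in $\mathcal B^j_{s,z'}=B(z',jR_s)$, and of norm at most $CMe^{-j^{1/3}}$.

Let $Z$ be even and supported in a ball $\mathcal B$, with $\|Z\|\le1$. For a ball $\mathcal B'$, let $c_s(\mathcal B')$ be the supremum of $\|[Z,U_\ell U_s^*AU_sU_\ell^*]\|$ over the operators $A$ supported in $\mathcal B'$ with $\|A\|\le1$. The usual Lieb-Robinson recursion reads
$$c_s(\mathcal B')\le2\cdot\mathbf 1_{\mathcal B'\cap\mathcal B\ne\emptyset}+2\int_s^\ell\frac{ds'}{s'}\sum_j\int_{\mathcal B^j_{s',z'}\cap\mathcal B'\ne\emptyset}\|K^j_{s',z'}\|\,c_{s'}(\mathcal B^j_{s',z'})\frac{dz'}{s'^3}.$$
Let $\phi(s)$ be the smallest constant such that, for every ball $\mathcal B'$ of radius $\varrho$,
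$$c_s(\mathcal B')\le\phi(s)(1+\varrho/s)^3\exp\big(-(d(\mathcal B',\mathcal B)/100R_\ell)^{1/3}\big).$$
Since $s'\ge s$, the integral over $z'$ has mass at most $C(1+\varrho/s)^3(jM)^3$. The polynomial weight of $\mathcal B^j_{s',z'}$ is at most $C(jM)^3$. Its exponential weight exceeds that of $\mathcal B'$ by a factor at most $e^{j^{1/3}/2}$. Hence
$$\phi(s)\le2+CM^7\int_s^\ell\phi(s')\frac{ds'}{s'},$$
and $\phi(1)\le\exp(CM^8)$.

We conclude by writing $\|[U_\ell^*WU_\ell,a_y^\#]\|=\|[W,U_\ell a_y^\#U_\ell^*]\|$, decomposing $W$ by (20), and using the subadditivity of $t\mapsto t^{1/3}$. ∎

*Proof of Lemma 6.3.* We use the doubling trick, as in [13]. Introduce a second copy $\tilde a$ of the fermions, and set, with $P^\perp=1-P$,
$$\gamma_{x,+}=a(P^\perp\delta_x)+\tilde a(P\delta_x),\qquad\gamma_{x,-}=a^*(P\delta_x)+\tilde a^*(P^\perp\delta_x).$$
These operators satisfy the canonical anticommutation relations and generate the doubled algebra. Their vacuum is $\Omega_0\otimes\widetilde\Omega_0$, where $\widetilde\Omega_0$ is the Slater state of $P^\perp$. Moreover $\sum\gamma^*\gamma=\mathcal N+\widetilde{\mathcal N}$, with $\widetilde{\mathcal N}\widetilde\Omega_0=0$.

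By the Combes-Thomas estimate, $P_{xy}$ decays exponentially, uniformly in $L$. Hence the hypothesis on $W_z$ holds with $\gamma$ in place of $a$ and $CK$ in place of $K$. We may thus use (20) for the modes $\gamma$.

Let $\Pi_j$ be the projector on the vacuum of the modes $\gamma$ in $B(z,jR_*)$, and set $\Pi_0=1$ and $\mathsf D_j=\Pi_j-\Pi_{j+1}$. An operator $A$ in the algebra of these modes satisfies $\|A\Pi_j\|=\|A(\Omega_0\otimes\widetilde\Omega_0)\|$. Since $W_z$ annihilates the vacuum, (20) gives $\|W_z\mathsf D_j\|\le2e^{-j^{1/3}}$ for $j\ge1$. We also have $\mathsf D_0W_z\mathsf D_0\ge-\mathsf D_0$.

The $\mathsf D_j$ are orthogonal projectors whose sum is the complement of the vacuum. By the Cauchy-Schwarz inequality,
$$W_z\ge-C\sum_{j\ge0}e^{-j^{1/3}/2}\,\mathsf D_j\ge-C\sum_{j\ge0}e^{-j^{1/3}/2}\sum_{|x-z|\le(j+1)R_*}\gamma_x^*\gamma_x.$$
Integrating over $z$ gives the lower bound $-CR_*^3(\mathcal N+\widetilde{\mathcal N})$. Taking the partial expectation in $\widetilde\Omega_0$ concludes the proof. ∎

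## References

[1] S. Aida and D. Stroock, Moment estimates derived from Poincaré and logarithmic Sobolev inequalities, Math. Res. Lett. 1 (1994).

[2] S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Comm. Math. Phys. 309 (2012).

[3] D. Bohm and D. Pines, A collective description of electron interactions III, Phys. Rev. 92 (1953).

[4] S. Bravyi, M. B. Hastings and S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010).

[5] É. Cancès, A. Deleurence and M. Lewin, A new approach to the modeling of local defects in crystals: the reduced Hartree-Fock case, Comm. Math. Phys. 281 (2008).

[6] É. Cancès and M. Lewin, The dielectric permittivity of crystals in the reduced Hartree-Fock approximation, Arch. Ration. Mech. Anal. 197 (2010).

[7] Á. Capel, T. Möbus and K. Schmidt-Brauns, Local ground-state stability under distant perturbations and weak errors in long-range quantum systems, arXiv:2612.06286.

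[8] I. Catto, C. Le Bris and P.-L. Lions, On the thermodynamic limit for Hartree-Fock type models, Ann. Inst. H. Poincaré Anal. Non Linéaire 18 (2001).

[9] W. De Roeck and M. Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, Comm. Math. Phys. 365 (2019).

[10] K. Gawędzki and A. Kupiainen, Block spin renormalization group for dipole gas and $(\nabla\phi)^4$, Ann. Phys. 147 (1983).

[11] E. Granet and M. Levin, Effect of slowly decaying long-range interactions on topological qubits, arXiv:2512.02809.

[12] C. Hainzl and R. Seiringer, General decomposition of radial functions on $\mathbb R^n$ and applications to $N$-body quantum systems, Lett. Math. Phys. 61 (2002).

[13] M. B. Hastings, The stability of free Fermi Hamiltonians, J. Math. Phys. 60 (2019).

[14] M. B. Hastings and T. Koma, Spectral gap and exponential decay of correlations, Comm. Math. Phys. 265 (2006).

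[15] M. B. Hastings and X.-G. Wen, Quasiadiabatic continuation of quantum states, Phys. Rev. B 72 (2005).

[16] A. E. Ingham, A note on Fourier transforms, J. London Math. Soc. 9 (1934).

[17] S. Lahbabi, The reduced Hartree-Fock model for short-range quantum crystals with defects, arXiv preprint (2013).

[18] M. F. Lapa and M. Levin, Stability of ground state degeneracy to long-range interactions, arXiv:2107.11396.

[19] D. Lazarovici and P. Pickl, A mean field limit for the Vlasov-Poisson system, Arch. Ration. Mech. Anal. 225 (2017).

[20] E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, Comm. Math. Phys. 28 (1972).

[21] S. Michalakis and J. P. Zwolak, Stability of frustration-free Hamiltonians, Comm. Math. Phys. 322 (2013).

[22] S. Teufel and T. Wessel, Lieb-Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions, arXiv:2507.03319.

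[23] Z. Wang and K. R. A. Hazzard, Locality of gapped ground states in systems with power-law decaying interactions, arXiv:2208.13057.

[24] D. A. Yarotsky, Ground states in relatively bounded quantum perturbations of classical lattice systems, Comm. Math. Phys. 261 (2006).
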